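\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{theor}{Theorem}[section]
\newtheorem{prop}[theor]{Proposition}
\newtheorem{lem}[theor]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\sgn}{\operatorname{sgn}}
\title{Single point gradient blow-up of type II\\ for the fractal Burgers equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We consider the fractal Burgers equation $u_t+uu_x+(-\partial_x^2)^{\alpha/2}u=0$ for $1/2\le\alpha<1$.
Smooth solutions may develop an infinite gradient. The singularities described so far are perturbations of inviscid shocks, and the only stable one among them requires $\alpha<2/3$.
We find a different mechanism. For an open set of odd initial data in $H^3(\R)$, the gradient blows up at a single point, at the rate $(T-t)^{-\alpha/\mu}$, where $\mu<\alpha$ solves an explicit transcendental equation.
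The final profile is a singular steady state, a cusp of order $|x|^{1-\alpha}$ with a universal coefficient.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Problem and main result}

The subject of this paper is the way in which a dissipation of order less than one modifies the birth of a shock. We study the problem
\begin{equation}\label{burgers}
u_t+uu_x+\Lambda u=0\quad\text{for }x\in\R,\ t>0,\qquad u(\cdot,0)=u_0,
\end{equation}
where $0<\alpha<1$ and $\Lambda=(-\partial_x^2)^{\alpha/2}$, that is,
$$\Lambda f(x)=k\int_0^\infty\frac{2f(x)-f(x+y)-f(x-y)}{y^{1+\alpha}}\,dy,\qquad
k=\frac{\Gamma(1+\alpha)}{\pi}\sin\frac{\pi\alpha}2 .$$
The data belong to the space $X$ of odd functions of $H^3(\R)$, and $T=T(u_0)$ is the maximal existence time. The solution stays bounded, and $T<\infty$ can only result from gradient blow-up. We put $\sigma=1-\alpha$. The equation is invariant under
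\begin{equation}\label{scaling}
u\mapsto r^{-\sigma}u(rx,r^\alpha t).
\end{equation}
Accordingly, blow-up is of type I if $(T-t)\|u_x(t)\|_\infty$ is bounded, and of type II otherwise.

For $\alpha\ge1$ smooth solutions are global \cite{DGV,KNS,DDL}. For $\alpha<1$, the occurrence of gradient blow-up was proved in \cite{ADV,KNS,DDL}, by arguments which do not describe the singularity. Descriptions came later. Chickering, Moreno-Vasquez and Pandya \cite{CMP} constructed, for $\alpha<2/3$, a stable blow-up governed by the generic self-similar profile of the inviscid equation, which leaves a cusp $|x|^{1/3}$. Oh and Pasqualotto \cite{OP} showed that the $j$-th smooth inviscid profile,with cusp $|x|^{1/(2j+1)}$, persists when $\alpha<2j/(2j+1)$. This gives examples for every $\alpha<1$, but the profiles with $j\ge2$ are unstable, even among odd functions. All these solutions are of type I, and the dissipation is negligible at their singularity.

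The restriction $\alpha<2/3$ is not technical. The core of the generic inviscid shock has width $(T-t)^{3/2}$, and for $\alpha>2/3$ this is less than the dissipative length $(T-t)^{1/\alpha}$. To our knowledge, the following questions have remained open:
\begin{center}\it
Is there a stable blow-up regime when $2/3\le\alpha<1$, and what are its rate and profile?\\
Can blow-up be of type II?
\end{center}
We answer both, stability being understood within the class of odd solutions. Let
\begin{equation}\label{defG}
G(z)=\frac{\Gamma(1+z)\,\cos\frac{\pi z}2}{\Gamma(1+z+\sigma)\,\sin\frac{\pi(z+\sigma)}2},\qquad
c_*=2G(\sigma)=\frac{\Gamma(1+\sigma)}{\Gamma(1+2\sigma)\sin\frac{\pi\sigma}2}.
\end{equation}
We shall see that $-c_*\sgn(x)|x|^\sigma$ is a singular steady state and that $G$ decreases on $(-\sigma,1+\alpha)$. Since $G(0)/c_*=\Gamma(1+2\sigma)/\Gamma(1+\sigma)^2>1$, there is a unique $\gamma\in(0,\sigma)$ such that $G(\gamma)=c_*$. We set
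$$\mu=\sigma-\gamma,\qquad \nu=\alpha+\gamma=1-\mu,$$
and we assume throughout that
\begin{equation}\label{hyp}
\mu<\alpha\qquad(\text{equivalently, }\nu>\sigma).
\end{equation}
As $\mu<1-\alpha$, this holds for all $\alpha\in[1/2,1)$.

\begin{theor}\label{main}
Assume \eqref{hyp}. There exists a nonempty open subset $\mathcal O$ of $X$ such that, for every $u_0\in\mathcal O$, we have $T<\infty$ and the following properties hold for some $c,C>0$.
\smallskip

(i) The origin is the only blow-up point, and $|u_x|\le C(1+|x|^{-\alpha})$ in $\R\times[0,T)$.
\smallskip

(ii) The blow-up is of type II. More precisely, for $t$ close to $T$,
\begin{equation}\label{rate}
c\,(T-t)^{-\alpha/\mu}\le\|u_x(t)\|_\infty\le C\,(T-t)^{-\alpha/\mu}.
\end{equation}

(iii) The limit $u(x,T)=\lim_{t\to T}u(x,t)$ exists and
\begin{equation}\label{profile}
u(x,T)=-c_*\sgn(x)|x|^{1-\alpha}+O(|x|^{\nu})\quad\text{as }x\to0.
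\end{equation}
Moreover, for $C(T-t)^{1/\mu}\le x\le c$,
\begin{equation}\label{inter}
c\,(T-t)x^\gamma\le u(x,t)-u(x,T)\le C\,(T-t)x^\gamma .
\end{equation}
\end{theor}

By density, $\mathcal O$ contains functions of $C_c^\infty(\R)$. Explicit sufficient conditions on $u_0$ are given in Theorem~\ref{crit}. Numerically, $\alpha/\mu\approx1.31$ for $\alpha=1/2$, $\alpha/\mu\approx2.28$ for $\alpha=2/3$, and \eqref{hyp} holds down to $\alpha\approx0.41$. For $1/2\le\alpha<2/3$, the new regime coexists with the stable inviscid one. We do not prove stability under perturbations that are not odd, nor that this regime is the only stable one for $\alpha\ge2/3$.

The exponent can be guessed as follows. The equation linearized at the singular steady state has a solution of the form $(T-t)x^\gamma-cx^\nu$. This perturbation becomes comparable with $x^\sigma$ at $x\sim(T-t)^{1/\mu}$, where the slope of the steady state is of order $(T-t)^{-\alpha/\mu}$. Condition \eqref{hyp} says that this length is shorter than the self-similar one. Such a picture is familiar from the type II solutions of Herrero and Vel\'azquez \cite{HV} for the semilinear heat equation.

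Our method comes from another problem. For the equation $u_t=\Delta_pu+|\nabla u|^q$, Attouchi and Souplet \cite{AS}, following Li and Souplet \cite{LS} and a device of Friedman and McLeod \cite{FM}, localized boundary gradient blow-up in two moves. First, an auxiliary function $J$ compares the derivative of the solution along a symmetry with a weight adapted to the singular steady state. Integration then shows that the solution is only weakly singular. Second, a nondegeneracy lemma, proved with barriers that regularize in time, removes weak singularities. We regard an odd solution of \eqref{burgers} as a solution of a nonlocal Dirichlet problem on the half-line, and the shock as a boundary gradient blow-up, and we apply this scheme with time translation as the symmetry. For local Hamilton--Jacobi equations, auxiliary functions built on $u_t$ were used in \cite{GH,AS2}.

\subsection{Outline of proof}

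We work with $v=-u$ on $x>0$ and with $U(x)=c_*x^\sigma$.
\smallskip

(a) {\it Preliminary estimates} (Section~\ref{secprel}). The inequality $G(0)>c_*$ gives a maximum principle for $v_x-U'$. If $v_x$ exceeds $U'$ only by lower order terms, then a bound $|v_t|\le C\eps x^\gamma$ is propagated.
\smallskip

(b) {\it Nondegeneracy} (Section~\ref{secnondeg}). If $v\le\theta U$ on $(0,r]$ for some $\theta<1$, then the gradient soon becomes $O(r^{-\alpha})$.
\smallskip

(c) {\it Well-prepared data} (Section~\ref{secdata}). We let an auxiliary global solution relax to an almost stationary state, and then perturb it.
\smallskip

(d) {\it Sharp gradient estimate} (Section~\ref{secsharp}). Conversely to (a), the bound on $v_t$ implies the bound on $v_x$, so that both hold up to blow-up. In local problems such an estimate comes from an ODE in the normal direction. We replace the ODE by an explicit inversion of the linearized stationary operator, proved in the Appendix.
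\smallskip

(e) {\it Final profile and lower estimate of the rate} (Section~\ref{secprofile}). These follow from (b) and (d).
\smallskip

(f) {\it The auxiliary function $J$} (Section~\ref{secJ}). It gives $v_t\ge c\eps x^\gamma$ outside the core. This forces blow-up and, through (b), yields the upper estimate of the rate.

\section{Local well-posedness and the singular steady state}

\subsection{Solutions and comparison}

The standard energy method (see \cite{KNS,DDL}) gives a unique maximal solution
$u\in C([0,T);X)\cap C^1([0,T);H^2)$, and $u_x$ is unbounded if $T<\infty$. We write
$$v=-u,\qquad w=v_x,\qquad D=U-v,\qquad Y=|D|+x|D_x|,$$
so that
\begin{equation}\label{eqs}
v_t=vv_x-\Lambda v,\qquad w_t=vw_x+w^2-\Lambda w.
\end{equation}
The functions $v,w,v_t$ are $C^1$. On compact subintervals of $[0,T)$ they have bounded $x$-derivatives and tend uniformly to $0$ as $|x|\to\infty$. In particular $|v|+|v_t|\le C\min(x,1)$ for $x>0$ on such intervals. Since $w_t>0$ at a negative minimum of $w$, any bound $w\ge-c$ with $c>0$ is preserved.

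Unless they are said to be even, functions on $(0,\infty)$ are extended as odd functions. Let
$$N_\pm(x,y)=k\bigl(|x-y|^{-1-\alpha}\pm(x+y)^{-1-\alpha}\bigr)>0,\qquad x,y>0.$$
If $f,g$ are odd and $f(x)=g(x)$, then
\begin{equation}\label{touch}
\Lambda f(x)-\Lambda g(x)=\int_0^\infty(g-f)(y)\,N_-(x,y)\,dy .
\end{equation}
For even functions the same holds with $N_+$. The kernel $N_-$ is symmetric and
\begin{equation}\label{tail}
c\,xy^{-2-\alpha}\le N_-(x,y)\le C\,xy^{-2-\alpha},\qquad y\ge2x.
\end{equation}
We introduce the linearized operators
$$\cA g=\Lambda g-(Ug)_x,\qquad \cL g=g_t+\Lambda g-(vg)_x=g_t+\cA g+(Dg)_x,$$
and note that $\cL v_t=0$.

\begin{lem}\label{mp}
Let $J$ be $C^1$ on $(0,\infty)\times[t_0,t_1]$, with $\Lambda J$ well defined. Suppose that $J>0$ for $t=t_0$ and outside some compact subset $\mathcal C$, and that $\cL J>0$ in $\mathcal C$. Then $J>0$.
\end{lem}

\begin{proof}
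At a first zero we would have $J_t\le0$, $J_x=0$ and, by \eqref{touch}, $\Lambda J\le0$. Hence $\cL J\le0$ there.
\end{proof}

\subsection{Power functions and a representation formula}

The next proposition is proved in the Appendix. Its constants depend only on $\alpha$.

\begin{prop}\label{linear}
(i) The function $G$ is decreasing on $(-\sigma,1+\alpha)$. For $z$ in this interval,
$\Lambda x^z=(z+\sigma)G(z)x^{z-\alpha}$. In particular $\sigma G(0)=2k/\alpha$.
\smallskip

(ii) There exist $s_0>0$, $z_-<-\sigma$, $z_+>1+\alpha$ and $\rho\in L^1_{loc}(0,\infty)$, with
\begin{equation}\label{rho}
|\rho(\xi)|\le C\xi^{-z_-}\ \ (\xi\le\tfrac12),\quad
|\rho(\xi)|\le \frac C{|1-\xi|}\ \ (\tfrac12\le\xi\le2),\quad
|\rho(\xi)|\le C\xi^{-z_+}\ \ (\xi\ge2),
\end{equation}
such that the operator
\begin{equation}\label{defR}
\cR f(x)=\frac{f(x)}{c_*}+s_0x^\gamma\int_0^xf(y)y^{-\gamma-1}dy+\int_0^\infty\rho(y/x)f(y)\frac{dy}y
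\end{equation}
has the following property. If $v\in X$ and $|vv_x-\Lambda v|\le\eps x^\gamma$ for $x>0$, then
\begin{align}
\bigl|D-\cR\bigl[\tfrac12x^{-\sigma}D^2\bigr]\bigr|&\le C\eps x^\nu,\label{rep1}\\
\bigl|xD_x-\cR\bigl[x^{-\sigma}(xDD_x-\tfrac\sigma2D^2)\bigr]\bigr|&\le C\eps x^\nu.\label{rep2}
\end{align}
\end{prop}

We denote by $|\cR|$ the operator \eqref{defR} with $|\rho|$ in place of $\rho$. Thus $|\cR|x^z=C_zx^z$ for $\gamma<z<z_+$.

By (i) we have $\Lambda U=UU'$, $\Lambda x=0$ and
\begin{equation}\label{symbol}
\cA x^z=p(z)x^{z-\alpha},\qquad p(z)=(z+\sigma)(G(z)-c_*).
\end{equation}
Here $p>0$ on $(-\sigma,\gamma)$, $p(\gamma)=0$, and $p<0$ on $(\gamma,1+\alpha)$.

Fix a smooth even function $\phi$, nonincreasing on $[0,\infty)$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $\gamma<z<1$, \eqref{touch} and \eqref{tail} give
\begin{equation}\label{cut}
\cA(x^z\phi)=p(z)x^{z-\alpha}+O(x)\ \text{ on }(0,1],\qquad
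\cA(x^z\phi)=O(x^{-2-\alpha})\ \text{ on }[1,\infty).
\end{equation}

\subsection{Well-prepared data}

Let $A\ge1$ and $\delta,\eps>0$. For $v_0\in X$, put $Z_0=v_0v_0'-\Lambda v_0$, and let $D_0,Y_0$ be the corresponding functions $D,Y$. We say that $v_0\in\mathcal W(A,\delta,\eps)$ if
\begin{align}
&-1\le v_0'\le U'+A\eps(1+x^{-\mu}),\quad |v_0|\le Ax^\sigma,\quad |Z_0|\le A\eps x^\gamma &&\text{for }x>0,\label{W1}\\
&|D_0|\le A\eps x^\nu&&\text{for }x\ge1,\label{W2}\\
&D_0\le\delta\eps x^\gamma,\qquad Z_0\ge\eps x^\gamma\bigl(1-Ax^{1-\gamma}-AY_0/U\bigr)&&\text{for }0<x\le1.\label{W3}
\end{align}
Theorem~\ref{main} is an immediate consequence of the next result.

\begin{theor}\label{crit}
(i) There exist $A\ge1$ and $\eps_1>0$, depending only on $\alpha$, such that $\mathcal W(A,\delta,\eps)$ has nonempty interior in $X$ for all $\delta>0$ and $\eps\in(0,\eps_1]$.
\smallskip

(ii) For each $A\ge1$ there exist $\delta,\eps_0>0$ such that the conclusions of Theorem~\ref{main} hold whenever $-u_0\in\mathcal W(A,\delta,\eps)$ with $\eps\le\eps_0$.
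\end{theor}

\section{Preliminary estimates: barriers for $v_x$ and $v_t$}\label{secprel}

In the first lemma, $U'=\sigma c_*|x|^{-\alpha}$ is even.

\begin{lem}\label{contact}
Let $B=b_1+b_2|x|^{-\mu}$ with $b_1,b_2\ge0$. Suppose that, at some time, the even function $E=U'+B-w$ is nonnegative and vanishes at $x_0>0$. Set $I=\int_0^\infty E(y)N_+(x_0,y)\,dy$. Then, at $x_0$,
\begin{equation}\label{contactineq}
w_t+\Bigl(1-\frac{c_*}{G(0)}\Bigr)I\le vB'+2U'B+B^2-\Lambda B.
\end{equation}
\end{lem}

\begin{proof}
At $x_0$ we have $w_x=U''+B'$ and $\Lambda w=\Lambda U'+\Lambda B+I$. Since $\Lambda U'=UU''+U'^2$, \eqref{eqs} gives
$$w_t=|U''|D-I+vB'+2U'B+B^2-\Lambda B.$$
Now $D(x_0)=\int_0^{x_0}(E-B)\le\int_0^{x_0}E$. By convexity, for $0<y<x_0$,
$$N_+(x_0,y)\ge2kx_0^{-1-\alpha}=\alpha\sigma G(0)x_0^{-1-\alpha}=\frac{G(0)}{c_*}|U''(x_0)|.$$
Therefore $|U''|D\le c_*I/G(0)$.
\end{proof}

By \eqref{hyp}, $\gamma<\nu-\mu<1$. Let $f=x^\gamma-\vartheta x^{\nu-\mu}\phi$, where $\vartheta>0$ is small. In view of \eqref{symbol} and \eqref{cut},
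\begin{equation}\label{deff}
\tfrac12x^\gamma\le f\le x^\gamma,\qquad 0\le xf'\le Cx^\gamma,\qquad
\cA f\ge cx^{\gamma-\mu}-Cx^\gamma\qquad\text{for }x>0.
\end{equation}

\begin{lem}\label{vt}
There exist $b_0\in(0,1)$ and $C>0$, depending only on $\alpha$, with the following property. Suppose that $t_1\le1$, $t_1<T$, that $w\le U'+b_0(1+x^{-\mu})$ for $t\le t_1$, and that $|v_t(\cdot,0)|\le ax^\gamma$ with $a>0$. Then $|v_t|\le Cax^\gamma$ for $t\le t_1$.
\end{lem}

\begin{proof}
We have $D_x\ge-b_0(1+x^{-\mu})$, hence $D\ge-Cb_0(x+x^{1-\mu})$. As $f,f'\ge0$, it follows that $(Df)_x\ge-Cb_0(x^\gamma+x^{\gamma-\mu})$. By \eqref{deff}, $\cL(e^{C't}f)>0$ if $b_0$ is small and $C'$ is large. We apply Lemma~\ref{mp} to $3ae^{C't}f\pm v_t$. These functions are positive for small and for large $x$, because $0<\gamma<1$.
\end{proof}

\section{Nondegeneracy of gradient blow-up}\label{secnondeg}

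The following lemma is the counterpart of \cite[Lemma 7.1]{AS}, with the optimal constant. Its barrier is akin to the moduli of continuity of \cite{KNS,Ki}, and the second step is a nonlinear lower bound for $\Lambda$ in the spirit of \cite{CV}.

\begin{lem}\label{nondeg}
Let $0<\theta<1$, $A\ge1$, $r>0$ and $t_0<t_1<T$. Suppose that, for $t\in[t_0,t_1]$,
$$v\le Ax^\sigma\ \text{ and }\ -1\le w\le A(1+x^{-\alpha})\ \text{ for }x>0,\qquad v\le\theta U\ \text{ for }0<x\le r.$$
Then, for $t\in(t_0,t_1]$,
$$\|w(t)\|_\infty\le C(\alpha,\theta,A)\bigl(1+r^{-\alpha}+(t-t_0)^{-1}\bigr).$$
\end{lem}

\begin{proof}
{\it Step 1. A strict supersolution.}
As $z\to\sigma$, we have $(z+\sigma)G(z)\to\sigma c_*$. So we may fix $z\in(\sigma,1)$ with $\theta z\le\sigma$ and $(z+\sigma)G(z)>\theta zc_*$. For small $a>0$, let $M=\theta c_*a^{z-1}$ and
$$S(x)=\min\bigl(Mx,\ \theta c_*x^z,\ \theta U(x)\bigr).$$
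The three functions realize the minimum on $(0,a]$, $[a,1]$ and $[1,\infty)$ respectively. We claim that, for $a$ small,
\begin{equation}\label{S}
\Lambda S-SS'\ge cx\quad\text{and}\quad S'\le U'\qquad\text{on }(0,1)\setminus\{a\}.
\end{equation}
On $(a,1)$, \eqref{touch} gives $\Lambda S\ge\theta c_*(z+\sigma)G(z)x^{z-\alpha}$, while $SS'\le\theta^2c_*^2zx^{z-\alpha}$. On $(0,a)$, using $\Lambda x=0$ and \eqref{tail}, we get
$$\Lambda S\ge\int_{2a}^{3a}M(y-a^{1-z}y^z)N_-(x,y)\,dy\ge c_zMa^{-\alpha}x,$$
with $c_z>0$ independent of $a$, while $SS'=\theta c_*a^{z-\sigma}Ma^{-\alpha}x$. This proves the first inequality. The second follows from $\theta z\le\sigma$ and $\theta a^{z-\sigma}\le\sigma$.
\smallskip

{\it Step 2. A regularizing barrier.}
For $0<t-t_0\le r^\alpha$, put $\ell^\alpha=\kappa(t-t_0)$ and $\bar v=\ell^\sigma S(x/\ell)$. Here $\kappa>0$ is small, so that $\ell\le r/2$. Let $\beta>0$. We show that $v<\bar v+\beta$ on $(0,r]$. This holds for $\ell\le x\le r$, for $x$ near $0$, and for $t$ near $t_0$. A first contact would thus occur at some $x\in(0,\ell)$. It cannot occur at the concave corner $x=a\ell$, since $v$ is $C^1$.

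At the contact point, $v_t\ge\bar v_t\ge-(M\kappa/\alpha)\ell^{-2\alpha}x$ and $v_x=\bar v_x$. By \eqref{touch} and \eqref{tail},
$$\Lambda v\ge\Lambda\bar v+\beta\sigma G(0)x^{-\alpha}-CAr^{-2\alpha}x.$$
Using \eqref{S} and $r^{-2\alpha}\le\kappa^2\ell^{-2\alpha}$, we obtain
$$0=v_t+\Lambda v-vv_x\ge\bigl(c-M\kappa/\alpha-CA\kappa^2\bigr)\ell^{-2\alpha}x+\beta\bigl(\sigma G(0)x^{-\alpha}-U'\bigr).$$
For small $\kappa$ the right-hand side is positive, a contradiction.

Letting $\beta\to0$, we get $v\le M\ell^{-\alpha}x$ on $(0,r]$. When $t-t_0>r^\alpha$, we use this with $t-r^\alpha$ in place of $t_0$. As $v\le Ar^{-\alpha}x$ for $x\ge r$, there is $C\ge1$ such that
$$v\le P(t)\,x\quad\text{for }x>0,\qquad P(t):=C\bigl(1+r^{-\alpha}+(t-t_0)^{-1}\bigr).$$

{\it Step 3. The gradient.}
Let $C'\ge\max(8,2A)$. Suppose that $\max w$ reaches the value $W=C'P(t)$ for the first time at $(x_1,t)$. Since $w(0,t)\le P$ and $w$ is even, we may take $x_1>0$. At this point $w_t\ge C'P'\ge-W^2$, so that $\Lambda w\le2W^2$ by \eqref{eqs}. Let $h=8x_1/C'\le x_1$. Then
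$$\int_{x_1}^{x_1+h}w\,dx\le2Px_1+x_1\le\tfrac12Wh,$$
whence $\Lambda w(x_1)\ge kh^{-1-\alpha}\int_{x_1}^{x_1+h}(W-w)\ge\frac k2Wh^{-\alpha}$. On the other hand, $2A\le W\le A(1+x_1^{-\alpha})$ gives $x_1^{-\alpha}\ge W/(2A)$. Thus $k(C'/8)^\alpha\le8A$, which is false for large $C'$.
\end{proof}

\section{Existence of well-prepared initial data: proof of Theorem~\ref{crit}(i)}\label{secdata}

In this section the constants $C$ depend only on $\alpha$. We first produce almost stationary states.

\begin{lem}\label{relax}
For every small $d>0$ there exists $v_1\in X$ such that, for $x>0$,
$$0\le v_1\le U,\quad-\tfrac14\le v_1'\le U',\quad|v_1v_1'-\Lambda v_1|\le Cdx^\gamma,\quad U-v_1\le Cd(x^{-\alpha}+x^\nu).$$
\end{lem}

\begin{proof}
{\it Step 1. Initial data.}
Fix a smooth odd function $V$ with $0<V'\le U'$, and $V'=U'$ for $x\ge1$. Then $V=U-a$ on $[1,\infty)$ for some $a>0$. It follows that $VV'-\Lambda V=O(x^{-\alpha})$ as $x\to\infty$, and so $|VV'-\Lambda V|\le CV'$. Define $\lambda$ and $R$ by $\lambda^\sigma=R^{\mu-\alpha}=d$, and let $v$ be the solution with initial data
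$$v(x,0)=\phi(x/R)\,\lambda^\sigma V(x/\lambda).$$
For $d$ small and some $\theta<1$, we have at $t=0$
\begin{equation}\label{inv}
0\le v\le\theta U,\qquad-\tfrac14\le w\le U'\qquad\text{for }x>0.
\end{equation}
For $x\le R/2$, the cut-off changes $\Lambda v$ by $O(xR^{-2\alpha})$. For $x\ge R/2$, both $v_t$ and $dw$ are $O(R^{\sigma-\alpha})$. All these terms are $O(dx^\gamma)$. Hence there is $C_0$ such that
\begin{equation}\label{init}
|v_t|\le C_0d\,(w+x^\gamma)\qquad\text{at }t=0.
\end{equation}

{\it Step 2. Global existence.}
The inequalities \eqref{inv} persist. Indeed, $v_t>0$ at a negative minimum of $v$ on $(0,\infty)$. At a first contact with $\theta'U$, where $\theta<\theta'<1$, we would have $v_t\le\theta'(\theta'-1)UU'<0$. Next, let $t_1<T$ and $B=\beta e^{C't}$, with $\beta>0$ and $C'>2\sup_{t\le t_1}\|w\|_\infty$. At a first contact of $w$ with $U'+B$, \eqref{contactineq} would give $C'B\le w_t\le2wB$, which is impossible. So $w\le U'$. By Lemma~\ref{nondeg}, $v$ is global. We take $v_1=v(\cdot,1)$.
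\smallskip

{\it Step 3. Decay of $v_t$.}
Since $D,D_x\ge0$, we have $\cL g\ge g_t+\cA g$ whenever $g,g_x\ge0$. In particular $\cL((2+t)x^\gamma)>0$. Let $\tilde w$ be the odd extension of the restriction of $w$ to $(0,\infty)$. By \eqref{eqs},
$$\cL\tilde w=2k\int_0^\infty\frac{w(y,t)\,dy}{(x+y)^{1+\alpha}}=2k(1+\alpha)\int_0^\infty\frac{v(y,t)\,dy}{(x+y)^{2+\alpha}}\ge0.$$
Also $w(0,t)\ge0$. By \eqref{init}, Lemma~\ref{mp} applies to $C_0d(\tilde w+(2+t)x^\gamma)\pm v_t$, and gives
\begin{equation}\label{decay1}
|v_t|\le Cd(x^{-\alpha}+x^\gamma)\qquad\text{for }t\le1.
\end{equation}
At $t=0$ we have $D\le ad$ for $x\le R$, and $D\le U\le c_*dx^\nu$ for $x\ge R$. Together with \eqref{decay1}, this gives the bound on $U-v_1$.

Now let $g=t^{-1}f(\xi)$ with $\xi=xt^{-1/\alpha}$. By \eqref{deff},
$$\cL g\ge t^{-2}\bigl(c\xi^{\gamma-\mu}-C\xi^\gamma\bigr)>0\qquad\text{for }\xi\le\xi_0,$$
with $\xi_0>0$ small. For $\xi\ge\xi_0$ and $t\le1$ we have $g\ge c(x^{-\alpha}+x^\gamma)$. Finally $g\ge\frac12t^{-1-\gamma/\alpha}x^\gamma$, which exceeds $|v_t|/d$ for all $x$ when $t$ is small. By \eqref{decay1} and Lemma~\ref{mp}, $|v_t|\le Cdg$. At $t=1$ this is the remaining assertion.
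\end{proof}

\begin{proof}[Proof of Theorem~\ref{crit}(i)]
Let $\eps$ be small and let $v_1$ be given by Lemma~\ref{relax}, with $d\ll\eps$. Set
$$v_0=v_1+\eps\chi,\qquad\chi=\frac3{|p(\nu)|}\,x^\nu\bigl(\phi(x)-\phi(x/h)\bigr),$$
where $h\in(0,1/2)$ is chosen below. Then $0\le\chi\le Cx^\nu$, $|\chi'|\le Cx^{-\mu}$, $\chi'\ge0$ on $(0,1]$, and $\chi=0$ for $x\ge2$. Hence $v_0$ satisfies \eqref{W2} and the bounds on $v_0,v_0'$ in \eqref{W1}, with $C$ in place of $A$ and $-\frac12$ in place of $-1$. On $(0,1]$ we have $D_0\le\min(U,Cdx^{-\alpha})$, which is at most $\frac12\delta\eps x^\gamma$ for $d$ small.

A direct computation gives
$$Z_0=(v_1v_1'-\Lambda v_1)-\eps\cA\chi-\eps(D_0\chi)_x-\eps^2\chi\chi'.$$
The last two terms vanish for $x\ge2$. For $x\le2$ we have $|(D_0\chi)_x|\le Cx^\gamma Y_0/U\le Cx^\gamma$ and, by \eqref{hyp}, $|\chi\chi'|\le Cx^\gamma$. By \eqref{cut} and scaling, $|\cA\chi|\le Cx^\gamma$, and
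$$-\cA\chi\ge x^\gamma\bigl(3-Cx^{1-\gamma}-C_1\min(1,h/x)\bigr)\quad\text{on }(0,1].$$
Since $\nu>\sigma$ and $v_1$ is Lipschitz, we can take $h$ so small that $v_0\le U/2$ on $(0,2C_1h]$. Then $C_1\min(1,h/x)\le\frac12+2C_1Y_0/U$. For $\eps$ and $d/\eps$ small, we conclude that $|Z_0|\le C\eps x^\gamma$ and
$$Z_0\ge\eps x^\gamma\bigl(2-Cx^{1-\gamma}-CY_0/U\bigr)\quad\text{on }(0,1].$$
Take $A$ larger than twice all the constants $C$. A perturbation of $v_0$ of size $\eta$ in $X$ changes $v_0'$ by $O(\eta)$, and changes $v_0$ and $Z_0$ by $O(\eta\min(x,1))$. Thus a neighborhood of $v_0$ lies in $\mathcal W(A,\delta,\eps)$.
\end{proof}

\section{The sharp gradient estimate}\label{secsharp}

From now on $A$ is fixed and $v_0$ satisfies \eqref{W1}--\eqref{W2}. Unless otherwise stated, the constants depend only on $\alpha$ and $A$, and $\eps$ is small in terms of $\alpha$ and $A$.

\begin{prop}\label{trap}
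There exist $C_*\ge1$ and $C>0$ such that, for $x>0$, $t\le1$ and $t<T$,
\begin{gather}
-1\le w\le U'+C\eps(1+x^{-\mu}),\qquad|v_t|\le C_*\eps x^\gamma,\label{trap1}\\
|v|\le Cx^\sigma,\qquad D\ge-C\eps x^\nu\ \text{ if }x\le1,\qquad|D|\le C\eps x^\nu\ \text{ if }x\ge1.\label{trap2}
\end{gather}
\end{prop}

\begin{proof}
Let $B=b(t)(1+|x|^{-\mu})$ with $b(t)=n\eps e^{3C_1t}$. The numbers $C_1$ and $n>A$ are chosen below, and then $\eps$ is taken so small that $b(1)\le b_0$. In this proof the constants $C$ do not depend on $n$ or $C_1$.

As long as $w\le U'+B$, Lemma~\ref{vt} gives $|v_t|\le C\eps x^\gamma$. Integrating this in time for $x\ge1$, and integrating the bounds on $w$ in space for $x\le1$, we get $|v|\le Cx^\sigma$. Consequently the right-hand side of \eqref{contactineq} is at most $C_1(1+x^{-\alpha})B$, and this fixes $C_1$. It suffices to show that $w<U'+B$ for $t\le1$, since \eqref{trap2} follows by the same integrations.

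Suppose that there is a first contact, at $(x_0,t_0)$. Then $w_t\ge3C_1B$ at this point. By Lemma~\ref{contact},
$$x_0<1\qquad\text{and}\qquad I\le Cb(t_0)\,x_0^{-\alpha-\mu}.$$
We freeze $t=t_0$, rescale by \eqref{scaling} with $r=x_0$, and keep the same letters for the rescaled functions. With $\eta=b(t_0)x_0^{\alpha-\mu}$, we now have $D_x=E-B$ and
\begin{gather*}
E\ge0,\quad E(1)=0,\quad\int_0^\infty\frac{E(y)\,dy}{|1-y|^{1+\alpha}}\le C\eta,\quad
\eta x^{-\mu}\le B\le\eta(1+x^{-\mu}),\\
|vv_x-\Lambda v|\le C(\eta/n)x^\gamma,\qquad|D|\le Cx^\sigma.
\end{gather*}
In particular,
\begin{equation}\label{harnack}
-2\eta\le D_x(1)\le-\eta,\qquad\int_0^\infty\frac{|D_x(y)|\,dy}{(1+y)^{1+\alpha}}\le C\eta,\qquad|D|\le C\eta(1+x)^{1+\alpha}.
\end{equation}

We evaluate \eqref{rep2} at $x=1$, treating in turn the three terms of $\cR$. The first one is $O(\eta^2)$. The second one is nonnegative, because an integration by parts gives
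$$\int_0^1y^{-\gamma-\sigma-1}\bigl(yDD_x-\tfrac\sigma2D^2\bigr)dy=\tfrac12D^2(1)+\tfrac\gamma2\int_0^1y^{-\gamma-\sigma-1}D^2dy.$$
The third one is bounded in absolute value by
$$\int_0^\infty|\rho(y)|\,y^{-\sigma}|D|\,\bigl(|D_x|+|D|/y\bigr)\,dy.$$
By \eqref{rho}, \eqref{harnack} and $z_-<-\sigma$, the part over $(0,\frac12)$ is $O(\eta^2)$. So is the part over $(\frac12,2)$, since there $|D_x|\le E+C\eta$, $|\rho|\le C|1-y|^{-1-\alpha}$, and $\rho$ is integrable. Fix $\vartheta\in(0,1)$ with $z_+-2\alpha\vartheta>1+\alpha$. For $y\ge2$,
$$y^{-\sigma}|D|\le C\min(1,\eta y^{2\alpha})\le C\eta^\vartheta y^{2\alpha\vartheta}.$$
By \eqref{rho} and \eqref{harnack}, the part over $(2,\infty)$ is therefore $O(\eta^{1+\vartheta})$. Altogether,
$$-\eta\ge D_x(1)\ge-C\eta^{1+\vartheta}-C\eta/n.$$
Since $\eta\le b(1)$, this is impossible if we choose $n$ large and then $\eps$ small.
\end{proof}

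\section{The final profile and the lower estimate of the rate}\label{secprofile}

The two lemmas below concern a fixed time $t\le1$, $t<T$. The first one describes the region where $v$ is close to $U$.

\begin{lem}\label{outer}
There exists $\eta_0\in(0,\frac12]$, depending only on $\alpha$, with the following property. Suppose that, for some $\tau\in(0,1]$,
\begin{equation}\label{hypouter}
D\le\tfrac12\eta_0U+2C_*\eps\tau x^\gamma\quad\text{on }(0,1].
\end{equation}
Then
\begin{equation}\label{estouter}
Y/U\le C_2\bigl((\eps\tau)^{1/2}x^{-\mu/2}+\eps x^{\alpha-\mu}\bigr)\quad\text{on }(0,1].
\end{equation}
\end{lem}

\begin{proof}
Define $\lambda\le1$ by $\lambda^\mu=4C_*\eps\tau/(c_*\eta_0)$. By \eqref{hypouter} and \eqref{trap2}, $|D|\le\eta_0U$ on $[\lambda,1]$. By Proposition~\ref{trap}, $Y\le Cx^\sigma$ on $(0,1]$ and $Y\le Cx$ on $[1,\infty)$. Put
$$\omega=\lambda^{\mu/2}x^{\sigma-\mu/2}+\eps x^\nu,\qquad m=\sup_{(0,1]}Y/\omega<\infty.$$
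Considering separately the intervals $[\lambda,1]$, $(0,\lambda)$ and $(1,\infty)$, we find
$$x^{-\sigma}|D|Y\le c_*\eta_0m\,\omega+C\lambda^{\mu/2}x^{\sigma-\mu/2}+C\eps x^{1+\alpha-\mu}\quad\text{for }x>0.$$
All the exponents here lie in $(\gamma,z_+)$, and $x^{1+\alpha-\mu}\le x^\nu$ on $(0,1]$. By \eqref{rep1}--\eqref{rep2},
$$Y\le2|\cR|\bigl[x^{-\sigma}|D|Y\bigr]+C\eps x^\nu.$$
Hence $m\le C(\alpha)\eta_0m+C$, and $m\le C$ if $\eta_0$ is small. This is \eqref{estouter}.
\end{proof}

The second lemma shows that a gap between $v$ and $U$ at one point spreads to all smaller scales.

\begin{lem}\label{inner}
For each $\eta\in(0,1)$ there exist $\theta\in(0,1)$ and $\eps_\eta>0$ with the following property. If $0<r\le1$, $\eps r^{\alpha-\mu}\le\eps_\eta$ and $D(r)\ge\eta U(r)$, then $v\le\theta U$ on $(0,r]$.
\end{lem}

\begin{proof}
Rescale so that $r=1$. With $\eps'=\eps r^{\alpha-\mu}$, \eqref{trap1} gives $|v_t|\le C\eps'x^\gamma$, and also $D\ge\eta c_*-C\eps'x$ for $x\ge1$. Let $L\ge2$, $\xi=\frac12\eta L^{-\sigma}$ and $\theta=1-\xi$. If $\eps'$ is small in terms of $\eta$ and $L$, then $v\le\theta U$ on $[1,L]$.

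Suppose that $\beta:=\sup_{(0,L]}(v-\theta U)>0$. The supremum is attained at some $x\in(0,1)$. The function $g=\theta U+\beta$ satisfies
$$\Lambda g-gg'=\theta\xi UU'+\beta\sigma(G(0)-\theta c_*)x^{-\alpha}\ge c\,\xi x^{\sigma-\alpha}.$$
Moreover $v\le g$ on $(0,L]$, and $v-g\le\xi U+C\eps'y$ at the points $y\ge L$. By \eqref{touch} and \eqref{tail}, we obtain at the point $x$
$$C\eps'x^\gamma\ge\Lambda v-vv_x\ge c\,\xi x^{\sigma-\alpha}-Cx(\xi L^{-2\alpha}+\eps').$$
By \eqref{hyp}, $x^{\sigma-\alpha}\ge x^\gamma\ge x$. Therefore $c\,\xi\le C\xi L^{-2\alpha}+C\eps'$. This fails if we choose $L$ large and then $\eps'$ small.
\end{proof}

\begin{prop}\label{lower}
Assume that $T\le1$. Then \eqref{hypouter} holds for all $t<T$ with $\tau=T-t$, and
$$|D(x,T)|\le C\eps x^\nu\ \text{ on }(0,1],\qquad\|w(t)\|_\infty\ge c\,\bigl(\eps(T-t)\bigr)^{-\alpha/\mu}.$$
\end{prop}

\begin{proof}
The limit $v(\cdot,T)$ exists by \eqref{trap1}. Suppose that $D(r,T)>\frac12\eta_0U(r)$ for some $r\in(0,1]$. The same is then true for all $t$ near $T$. By Lemma~\ref{inner}, $v\le\theta U$ on $(0,r]$ for these times. By Lemma~\ref{nondeg}, $w$ stays bounded as $t\to T$, a contradiction.

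Hence $D(\cdot,T)\le\frac12\eta_0U$ on $(0,1]$, and \eqref{hypouter} follows from the bound on $v_t$. Letting $t\to T$ in \eqref{estouter} gives the estimate of $D(\cdot,T)$. Finally, with $\lambda$ as in the proof of Lemma~\ref{outer}, we have $v(\lambda,t)\ge U(\lambda)/2$. Thus $\|w(t)\|_\infty\ge c\lambda^{-\alpha}$.
\end{proof}

\section{The auxiliary function $J$ and the proof of Theorem~\ref{crit}(ii)}\label{secJ}

Given $t_*>0$, we put $\tau=t_*-t$ and consider
$$J=v_t-\eps\Psi,\qquad
\Psi=x^\gamma\Bigl[\tfrac14+\tau^q+\tfrac14x^{\alpha-\mu}-K(\eps\tau)^{1/2}x^{-\mu/2}-Hx^{1-\gamma}\Bigr],$$
where $q=(\alpha-\mu)/(2\alpha)\in(0,\frac12)$. The term containing $K$ switches the weight off in the core, where $v$ departs from $U$. The term containing $H$ does the same for large $x$.

\subsection{Parabolic inequality for $J$}

\begin{prop}\label{J}
There exist $T_0\in(0,1)$, $x_1\in(0,1)$ and $K_1\ge1$ with the following property. Assume the second inequality in \eqref{W3}. Let $t_*\le T_0$ and $0<t_1<\min(T,t_*)$, and suppose that \eqref{hypouter} holds for $t\le t_1$ with $\tau=t_*-t$. Then
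\begin{equation}\label{vtlow}
v_t\ge\tfrac18\eps x^\gamma\qquad\text{for }(K_1\eps\tau)^{1/\mu}\le x\le x_1,\quad t\le t_1.
\end{equation}
\end{prop}

\begin{proof}
Take $H=A+C_*+1$ and require $T_0^q\le\frac14$. Since $v_t\ge-C_*\eps x^\gamma$, we have $J>0$ outside the compact set
$$\mathcal C=\bigl\{(x,t):\ x\le1,\ t\le t_1,\ K(\eps\tau)^{1/2}x^{-\mu/2}\le C_*+1\bigr\}.$$
In $\mathcal C$ we have $|\Psi|+x|\Psi_x|\le Cx^\gamma$, with $C$ independent of $K$. By \eqref{W3} and \eqref{estouter}, $J>0$ at $t=0$ provided that $K\ge AC_2$ and $AC_2\eps<\frac14$.

We next estimate $\cL\Psi=\Psi_t+\cA\Psi+(D\Psi)_x$ in $\mathcal C$. We have
$$x^{-\gamma}\Psi_t=-q\tau^{q-1}+\tfrac12K\eps^{1/2}\tau^{-1/2}x^{-\mu/2}.$$
By \eqref{symbol},
$$x^{-\gamma}\cA\Psi=-c_1x^{-\mu}-c_2K(\eps\tau)^{1/2}x^{-\alpha-\mu/2}+c_3Hx^\mu,$$
where $c_1=-\frac14p(\nu-\mu)$, $c_2=p(\gamma-\frac\mu2)$ and $c_3=-p(1)$ are positive. By \eqref{estouter},
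$$x^{-\gamma}|(D\Psi)_x|\le CY/x\le C_3\bigl((\eps\tau)^{1/2}x^{-\alpha-\mu/2}+\eps x^{-\mu}\bigr),$$
with $C_3$ independent of $K$. Fix $K\ge\max(1,AC_2,2C_3/c_2)$ and let $C_3\eps\le c_1$. Then
$$x^{-\gamma}\cL\Psi\le-q\tau^{q-1}+c_3H+\tfrac12K\eps^{1/2}\tau^{-1/2}x^{-\mu/2}\bigl(1-c_2\tau x^{-\alpha}\bigr).$$
The last term is nonpositive if $x^\alpha\le c_2\tau$. Otherwise it is at most $C\eps^{1/2}\tau^{q-1}$. Choose $T_0$ so that also $qT_0^{q-1}>2c_3H$. For $\eps$ small we obtain $\cL\Psi<0$, that is, $\cL J>0$ in $\mathcal C$.

By Lemma~\ref{mp}, $J>0$. This gives \eqref{vtlow} with $K_1=256K^2$ and $Hx_1^{1-\gamma}=\frac1{16}$.
\end{proof}

\subsection{Proof of Theorem~\ref{crit}(ii)}

Let $\delta=T_0/32$ and $v_0\in\mathcal W(A,\delta,\eps)$, with $\eps$ small.
\smallskip

{\it Blow-up occurs.} Suppose that $T>T_0/2$, and take $t_*=T_0$, $t_1=T_0/2$. By \eqref{W3} and \eqref{trap1}, for $x\le1$ and $t\le t_1$,
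$$D\le(\delta+C_*t)\eps x^\gamma\le2C_*\eps\tau x^\gamma.$$
So Proposition~\ref{J} applies. Integrating \eqref{vtlow} over $(0,t_1)$ at $x=(K_1\eps T_0)^{1/\mu}$, we get
$$D(x,t_1)\le(\delta-T_0/16)\eps x^\gamma=-\delta\eps x^\gamma.$$
By \eqref{trap2}, this forces $\delta\le Cx^\alpha$, which is false for small $\eps$. Hence $T\le T_0/2$.
\smallskip

{\it Blow-up set and profile.} Assertion (i) of Theorem~\ref{main} follows from \eqref{trap1}. Proposition~\ref{lower} gives \eqref{profile} and the lower bound in \eqref{rate}. It also allows us to apply Proposition~\ref{J} with $t_*=T$ and any $t_1<T$. Put $r(t)=(K_1\eps(T-t))^{1/\mu}$. As $r$ is decreasing, we may integrate \eqref{vtlow} and \eqref{trap1} over $(t,T)$ to obtain
$$\tfrac18\eps(T-t)x^\gamma\le D(x,t)-D(x,T)\le C_*\eps(T-t)x^\gamma\qquad\text{for }r(t)\le x\le x_1.$$
This is \eqref{inter}.
\smallskip

{\it Upper estimate of the rate.} Taking $x=r=r(t)$ in the last inequality, we get, for $t$ close to $T$,
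$$D(r,t)\ge r^\sigma\Bigl(\frac1{8K_1}-C\eps r^{\alpha-\mu}\Bigr)\ge\eta U(r),$$
with $\eta\in(0,1)$ independent of $t$. By Lemma~\ref{inner}, there is $\theta<1$ such that $v(\cdot,t)\le\theta U$ on $(0,r(t)]$ for all $t$ close to $T$. In particular $v\le\theta U$ on $(0,r(t)]\times[2t-T,t]$. Lemma~\ref{nondeg} now yields
$$\|w(t)\|_\infty\le C\bigl(1+r(t)^{-\alpha}+(T-t)^{-1}\bigr)\le C\bigl(\eps(T-t)\bigr)^{-\alpha/\mu},$$
since $\alpha>\mu$. This completes the proof of Theorem~\ref{crit}, and hence of Theorem~\ref{main}. \hfill$\square$

\section{APPENDIX. The linearized stationary operator (Proposition~\ref{linear})}

The structure of poles and zeros used here is the same as for meromorphic L\'evy processes \cite{KKP}. We give a direct argument.

\begin{proof}[Proof of Proposition~\ref{linear}(i)]
Define
$$\mathcal Kf(x)=\int_0^\infty f(x\xi)\,\varkappa(\xi)\,d\xi,\qquad
\varkappa(\xi)=\frac k\alpha\Bigl[\frac{\sgn(1-\xi)}{|1-\xi|^\alpha}-\frac1{(1+\xi)^\alpha}+\frac2{\xi^\alpha}\Bigr].$$
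For compactly supported $f\in C^1(\R)$, an integration by parts shows that $\Lambda f$ is the derivative of $\frac k\alpha f*(\sgn(\cdot)|\cdot|^{-\alpha})$. If $f$ is odd, this convolution differs from $x^\sigma\mathcal Kf$ by a constant on $(0,\infty)$. Thus
\begin{equation}\label{prim}
(x^\sigma\mathcal Kf)'=\Lambda f\quad\text{on }(0,\infty).
\end{equation}
This extends to $f\in X$ and to $f=x^z$ with $-\sigma<z<1+\alpha$. Indeed, one cuts $f$ off near the given point and differentiates the remainder under the integral sign.

Write $(1-\xi)^{-\alpha}=\sum_{j\ge0}a_j\xi^j$, so that $0<a_j\le Cj^{-\sigma}$ for $j\ge1$. Then
$$\frac\alpha{2k}\varkappa(\xi)=\xi^{-\alpha}+\sum_{j\text{ odd}}a_j\xi^j\quad(\xi<1),\qquad
\frac\alpha{2k}\varkappa(\xi)=-\sum_{j\ge2\text{ even}}a_j\xi^{-\alpha-j}\quad(\xi>1).$$
For $-\sigma<\operatorname{Re}z<1+\alpha$, termwise integration gives $\mathcal Kx^z=\tilde G(z)x^z$, where
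\begin{equation}\label{series}
\tilde G(z)=\frac{2k}\alpha\Bigl[\ \sum_{j\text{ odd}}\frac{a_j}{z+1+j}+\sum_{j\ge0\text{ even}}\frac{a_j}{z+\sigma-j}\ \Bigr].
\end{equation}
This series is meromorphic in $\mathbb C$. For $-1<z<-\sigma$, the same expansion shows that it equals $\int_0^\infty\xi^z\bigl(\varkappa-\frac{2k}\alpha\xi^{-\alpha}\bigr)d\xi$. In terms of the Beta function, this integral is
\begin{multline*}
\frac k\alpha\bigl[\mathrm B(1+z,\sigma)-\mathrm B(-z-\sigma,\sigma)-\mathrm B(1+z,-z-\sigma)\bigr]\\
=\frac k\alpha\,\frac{\Gamma(\sigma)\Gamma(1+z)}{\Gamma(1+z+\sigma)}\Bigl[1+\frac{\sin\pi\sigma-\sin\pi z}{\sin\pi(z+\sigma)}\Bigr]=G(z),
\end{multline*}
by the reflection formula. Hence $\tilde G=G$. The monotonicity of $G$ is read from \eqref{series}, and the formula for $\Lambda x^z$ from \eqref{prim}. Finally, a direct integration gives $\Lambda\sgn=\frac{2k}\alpha x^{-\alpha}$ for $x>0$.
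\end{proof}

\begin{proof}[Proof of Proposition~\ref{linear}(ii)]
By \eqref{series}, $\operatorname{Im}G<0$ in the upper half-plane, and $|G(iy)|\le Cy^{-\sigma}$ for $y\ge1$. So $F=1/(G-c_*)$ is meromorphic, real on the real axis, and maps the upper half-plane into itself. Its poles are the solutions $z_j$, $j\in\mathbb Z$, of $G=c_*$, and they are real. We number them increasingly, with $z_0=\gamma$. Then $z_-:=z_{-1}<-\sigma$ and $z_+:=z_1>1+\alpha$.

By Nevanlinna's representation of such functions \cite[Chapter II]{Do},
$$F(z)=e_0+e_1z+\sum_js_j\Bigl(\frac1{z_j-z}-\frac{z_j}{1+z_j^2}\Bigr),\qquad e_0\in\R,\quad e_1\ge0,\quad s_j>0.$$
Since $F(iy)=-1/c_*+O(y^{-\sigma})$, we have $e_1=0$ and
$$\sum_js_j\int_1^\infty\frac{dy}{z_j^2+y^2}=\int_1^\infty\operatorname{Im}F(iy)\,\frac{dy}y<\infty.$$
Therefore $\sum_js_j/|z_j|<\infty$. Letting $z=iy$ with $y\to\infty$ to identify the constant term, we obtain
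\begin{equation}\label{inverse}
\frac1{c_*-G(z)}=\frac1{c_*}+\sum_j\frac{s_j}{z-z_j}.
\end{equation}
Set
$$\rho(\xi)=\sum_{j\le-1}s_j\xi^{-z_j}\quad(\xi<1),\qquad\rho(\xi)=-\sum_{j\ge1}s_j\xi^{-z_j}\quad(\xi>1).$$
The summability of $s_j/|z_j|$ shows that $\rho$ is locally integrable and that $|\rho(\xi)|\le C/|\log\xi|$. It also gives the other two bounds in \eqref{rho}. By \eqref{inverse}, $\cR x^z=x^z/(c_*-G(z))$ for $\gamma<\operatorname{Re}z<1+\alpha$.

The operators $\cR$ and $c_*-\mathcal K$ are multiplicative convolutions with measures that are finite against the weight $\xi^\sigma$. Their Mellin transforms are reciprocal on the line $\operatorname{Re}z=\sigma$. Hence $\cR(c_*-\mathcal K)g=g$ for every continuous $g$ with $|g|\le Cx^\sigma$.

Now let $v\in X$, $Z=vv_x-\Lambda v$ and $\Xi(x)=\int_0^xZ$. By \eqref{prim}, $\frac12v^2-x^\sigma\mathcal Kv=\Xi$. Also $\frac12U^2=x^\sigma\mathcal KU$. Subtracting, we find $(c_*-\mathcal K)D=x^{-\sigma}(\frac12D^2-\Xi)$, so that
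$$D=\cR\bigl[x^{-\sigma}(\tfrac12D^2-\Xi)\bigr].$$
The operator $x\partial_x$ commutes with $\cR$. Differentiation under the integral is legitimate, because $x\partial_x$ of the bracket is continuous and $O(x^\sigma+x)$. This gives
$$xD_x=\cR\bigl[x^{-\sigma}(xDD_x-\tfrac\sigma2D^2-xZ+\sigma\Xi)\bigr].$$
Since $x^{-\sigma}(|\Xi|+x|Z|)\le2\eps x^\nu$ and $\gamma<\nu<z_+$, estimates \eqref{rep1} and \eqref{rep2} follow.
\end{proof}

\end{document}
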